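\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{amsthm, amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\aut}{Aut}
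\DeclareMathOperator{\saut}{SAut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\slgrp}{SL}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Infinite transitivity from two unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a generically flexible affine variety of dimension $n \geq 2$, every $\Ga$-subgroup generates, together with one of its conjugates, a group which is infinitely transitive on its open orbit. This settles a conjecture of Arzhantsev, Kuyumzhiyan and Zaidenberg with the least possible number of generators. We also show that $n+1$ conjugates suffice for the whole smooth locus of a flexible variety, and that these groups interpolate volume-preserving jets.
\end{abstract}

\maketitle

\section{Introduction}

The general theory of \emph{flexible varieties} goes back to the 2013 paper \cite{AFKKZ} of Arzhantsev, Flenner, Kaliman, Kutzschebauch and Zaidenberg. We work over an algebraically closed field $\kk$ of characteristic zero, and varieties are irreducible. A \emph{$\Ga$-subgroup} of $\aut(X)$ is the image of a non-trivial algebraic action of the additive group on $X$. All these subgroups together generate a group denoted by $\saut(X)$.

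\begin{definition}[\cite{AFKKZ}, \cite{AKZ}]
An affine variety $X$ is \emph{generically flexible} if $\saut(X)$ has an open orbit $\Omega \subseteq X$. It is \emph{flexible} if $\Omega$ is the smooth locus of $X$.
\end{definition}

Affine spaces, semisimple groups and affine toric varieties without torus factor are flexible. The interest of the notion comes from interpolation on finite sets. Write $Y^{[m]}$ for the set of $m$-tuples of distinct points of $Y$, and call an action on $Y$ \emph{infinitely transitive} if it is transitive on $Y^{[m]}$ for every $m$.

\begin{theorem}[{\cite[Theorem 2.2]{AFKKZ}}]
\label{thm-afkkz}
If $X$ is generically flexible and $\dim X \geq 2$, then $\saut(X)$ acts infinitely transitively on $\Omega$.
\end{theorem}

The proof calls for new $\Ga$-subgroups as $m$ grows. In 2019, Arzhantsev, Kuyumzhiyan and Zaidenberg proposed that this can be avoided.

\begin{conjecture}[{\cite[Conjecture 1.1]{AKZ}}]
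\label{conj}
Every generically flexible affine variety of dimension at least two admits finitely many $\Ga$-subgroups which generate a group acting infinitely transitively on its open orbit.
\end{conjecture}

They proved the conjecture for toric varieties without torus factor that are smooth in codimension two, and showed that three subgroups are enough for $\Aff^n$. Andrist gave three explicit subgroups for the complex affine space \cite{An19} and for the quadratic cone $xy = z^2$ \cite{An23}. On the punctured plane, two suitable root subgroups suffice, see \cite{CT} and the references there. For many other pairs of root subgroups of the plane, Andrist and Arzhantsev recently obtained an open orbit on $(\Aff^2)^m$ for every $m$; we quote this from \cite[Section 1.1]{Dv}. These results concern explicit vector fields on particular varieties, and we know of no earlier treatment of the general case.

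Our main result proves the conjecture and allows the generators to be prescribed up to conjugation. We write $\Omega^G$ for the set of points of $\Omega$ fixed by $G$, and give the empty set codimension $\infty$.

\begin{theorem}
\label{mainthm}
Let $X$ be a generically flexible affine variety of dimension $n \geq 2$. Let $H_1, \dots, H_N$, with $N \geq 2$, be any $\Ga$-subgroups of $\aut(X)$, not necessarily distinct. Then there exist $g_2, \dots, g_N \in \saut(X)$ such that
\[
G = \langle H_1, \, g_2 H_2 g_2^{-1}, \dots, \, g_N H_N g_N^{-1} \rangle
\]
acts infinitely transitively on $\Omega \setminus \Omega^G$, and
\[
\codim \Omega^G \geq \codim \Omega^{H_1} + \dots + \codim \Omega^{H_N}.
\]
\end{theorem}

Since each $\Omega^{H_j}$ has codimension at least one, taking all $H_j$ equal gives the following.

\begin{cor}
\label{maincor}
Let $X$ be as above and let $H \subset \aut(X)$ be a $\Ga$-subgroup.
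\begin{enumerate}
\item Two conjugates of $H$ generate a group that is infinitely transitive on its open orbit. The complement of this orbit in $\Omega$ has codimension at least two. In particular, Conjecture \ref{conj} holds.
\item Some $n+1$ conjugates of $H$ generate a group that is infinitely transitive on all of $\Omega$.
\item If $H$ has no fixed point in $\Omega$, then two conjugates suffice in {\rm (2)}.
\end{enumerate}
\end{cor}

A single $\Ga$-subgroup has orbits of dimension at most one, so the number two is optimal. Part (3) applies to semisimple groups, to the Danielewski surface $z^2 - z = xy$, and to $\Aff^n$, where it lowers the number of generators in \cite{AKZ} and \cite{An19} from three to two.

Our method shares an ingredient with the construction of tame sets by Andrist and Ugolini \cite[Propositions 2.3 and 2.5]{AU}. Their set consists of points reached at integer times along one orbit of a unipotent flow. Once the kernel of a vector field separates these points, they steer each point independently by multiplying the field with an interpolating function from its kernel. We cannot take such \emph{shears} as generators, as there are too many of them. Instead we use them to select the second generator, by putting its $1$-jets in general position at integer times along the orbits of the first. The first flow then transports these jets to any given pair of points, where they span all $1$-jets up to scalar linear parts. A commutator argument passes from two points to any number of points.

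In the algebraic setting, shears were used in \cite{KZ} and \cite{AFKKZ}, and our Proposition \ref{prop-trans} is a variant of \cite[Theorem 4.14]{AFKKZ}. The use of transversality to make a pair of vector fields bracket generating is due, in the smooth category, to Lobry \cite{Lo}. The commutator argument is modelled on Ribet's lemma on subgroups of products of perfect groups \cite{Ri}.

\bigskip

The shears are constructed in Section \ref{secshears}, and the commutator argument is given in Section \ref{secbrackets}. We combine the two in Section \ref{secmain} to prove Theorem \ref{mainthm}. In Section \ref{secjets} we show that the same groups interpolate volume-preserving jets of every order.

\bigskip

From now on, $X$ is generically flexible of dimension $n \geq 2$ and $S = \saut(X)$. The following standard facts will be used throughout.

\begin{remark}
\label{remfacts}
The $\Ga$-subgroups are the flows of the non-zero locally nilpotent derivations (LNDs) of $\kk[X]$, which we regard as vector fields.
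\begin{enumerate}
\item The fixed points of the flow of an LND $\delta$ are the zeros of $\delta$. All other points have trivial stabilizer. We write $Z_\delta$ for the set of zeros of $\delta$ in $\Omega$.
\item If $f \in \ker \delta$, then the \emph{shear} $f \delta$ is an LND. Its time-$t$ map pulls $a \in \kk[X]$ back to $\sum_{j \geq 0} t^j f^j \delta^j(a)/j!$.
\item For $\delta \neq 0$ there is an $s \in \kk[X]$ with $0 \neq h := \delta(s) \in \ker \delta$. Then $\kk[X]_h$ is the polynomial ring $(\ker \delta)_h[s]$, see \cite[Chapter 1]{Fr}.
\item The values of the LNDs span $T_x X$ for every $x \in \Omega$, see \cite[Corollary 1.21]{AFKKZ}.
\end{enumerate}
\end{remark}

\section{Shears and the jets of a vector field}
\label{secshears}

Let $x \in \Omega$, with maximal ideal $\fm_x$. A vector field has \emph{order at least $r$} at $x$ if its coefficients in local coordinates lie in $\fm_x^r$. A field $V$ vanishing at $x$ has a linear part $V'(x) \in \End(T_x X)$. Thus the space $J_x$ of $1$-jets of vector fields at $x$ fits into an exact sequence
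\[
0 \to \End(T_x X) \to J_x \to T_x X \to 0 .
\]
Since $X$ need not have a volume form, it is convenient to ignore traces. We set
\[
E_x = J_x / (\kk \cdot \id), \qquad d = \dim E_x = n^2 + n - 1,
\]
and write $[V]_x \in E_x$ for the class of a field $V$. The spaces $E_x$ form a vector bundle $E$ over $\Omega$, on which $S$ acts by push-forward. The action of $g \in S$ on $E_x$ depends only on the $2$-jet of $g$ at $x$.

Let $E^\circ \subset E$ be the open set of classes with non-zero value in the tangent space. Let $\cE_m$ be the variety of $m$-tuples of elements of $E^\circ$ with pairwise distinct base points. It has dimension $m(n+d)$. The goal of this section is the following.

\begin{proposition}
\label{prop-trans}
The group $S$ acts transitively on $\cE_m$ for every $m \geq 1$.
\end{proposition}

\subsection{Separating points by a kernel}

Fix $\bx = (x_1, \dots, x_m) \in \Omega^{[m]}$ and put $T = T_{x_1} X$.

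\begin{definition}
An LND $\delta$ is \emph{adapted} to $\bx$ if the following hold:
\begin{enumerate}
\item $\delta(x_1) \neq 0$;
\item every $\ell \in T^*$ with $\ell(\delta(x_1)) = 0$ is the differential at $x_1$ of an element of $\ker \delta$;
\item for each $i \geq 2$, some element of $\ker \delta$ separates $x_1$ from $x_i$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem-adapted}
The values at $x_1$ of the LNDs adapted to $\bx$ span $T$.
\end{lemma}

\begin{proof}
Let $\delta \neq 0$ be an LND, and choose $s$ and $h$ as in Remark \ref{remfacts}(3). Then $\{h \neq 0\} \cong Q \times \Aff^1$ with $\dim Q = n - 1 \geq 1$, and $\delta = h \, \partial / \partial s$. The regular functions on $Q$ are the fractions $a/h^j$ with $a \in \ker \delta$. Hence $\delta$ is adapted to every tuple of points of $\Omega \cap \{h \neq 0\}$ with distinct images in $Q$. These tuples form a dense open subset of $\Omega^{[m]}$.

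By Remark \ref{remfacts}(4) there are $n$ LNDs which are linearly independent at a general point. They are all adapted to a general tuple, so the lemma holds for such a tuple. Its statement is invariant under $S$, and $S$ is transitive on $\Omega^{[m]}$ by Theorem \ref{thm-afkkz}. So it holds for all tuples.
\end{proof}

\subsection{Interpolation}

Let $S_{\bx} \subset S$ be the subgroup of elements that fix $x_1$ and have the same $2$-jet as the identity at $x_2, \dots, x_m$. Let $z$ be local coordinates centred at $x_1$.

\begin{lemma}
\label{lem-shear}
Let $\delta$ be adapted to $\bx$ and put $v = \delta(x_1)$. Let $\ell \in T^*$ with $\ell(v) = 0$, let $r \in \{1,2\}$ and let $t \in \kk$. Then $S_{\bx}$ contains an element whose expansion at $x_1$ is
\[
z \mapsto z + t \, \ell(z)^r \, v + (\text{terms of degree} > r).
\]
\end{lemma}

\begin{proof}
Choose $u \in \ker \delta$ with $u(x_1) = 0$ and differential $\ell$ at $x_1$. Multiplying suitable separating functions, we obtain $w \in \ker \delta$ with $w(x_1) = 1$ and $w(x_i) = 0$ for $i \geq 2$. The function $f = u^r w^3 \in \ker \delta$ lies in $\fm_{x_i}^3$ for $i \geq 2$, and it equals $\ell(z)^r$ modulo $\fm_{x_1}^{r+1}$. By Remark \ref{remfacts}(2), the time-$t$ map of $f \delta$ has the required properties.
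\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-trans}]
By Theorem \ref{thm-afkkz}, it is enough to connect two elements of $\cE_m$ with the same base points $\bx$. The group $S_{\bx}$ acts trivially on $E_{x_i}$ for $i \geq 2$. We can therefore adjust one entry at a time, and it remains to show that $S_{\bx}$ is transitive on $E^\circ_{x_1}$.

By Lemma \ref{lem-adapted}, $T$ has a basis consisting of values of adapted LNDs. Lemma \ref{lem-shear} with $r = 1$ realizes every elementary matrix in this basis as the differential of an element of $S_{\bx}$. Hence the differentials of $S_{\bx}$ include $\slgrp(T)$, which is transitive on $T \setminus \{0\}$ because $n \geq 2$. Conjugation by $S_{\bx}$ preserves adaptedness. So every non-zero $v \in T$ is the value of an adapted LND.

Now fix $a \in T \setminus \{0\}$. The classes in $E_{x_1}$ with value $a$ form an affine space over $\End(T)/(\kk \cdot \id) \cong \fsl(T)$. The map of Lemma \ref{lem-shear} with $r = 2$ sends the $1$-jet $a + Az$ to
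\[
a + Az + 2t \, \ell(a) \, \ell(z) \, v .
\]
It thus acts on this affine space as the translation by $2t \, \ell(a) \, v \otimes \ell$. The operators $v \otimes \ell$ with $\ell(v) = 0$ span $\fsl(T)$. The same is true of those with $\ell(a) \neq 0$ in addition, because the quadric $\{\ell(v) = 0\} \subset T \times T^*$ is irreducible. Hence $S_{\bx}$ induces all translations, and the proof is complete.
\end{proof}

\section{From two points to finitely many points}
\label{secbrackets}

Let $U \subseteq \Omega$ be a non-empty open set and let $\fg$ be a Lie algebra of regular vector fields on $U$. For $(p,q) \in U^{[2]}$ we consider the condition
\begin{equation}
\label{cond}
\fg \to E_p \oplus E_q, \quad V \mapsto ([V]_p, [V]_q), \quad \text{is surjective.}
\end{equation}

We use the following rules for brackets at a point $x$. If $V$ and $W$ have orders at least $r$ and $s$, then $[V,W]$ has order at least $r+s-1$. If $W(x) = 0$, then $[V,W](x) = W'(x) V(x)$. If $V(x) = 0$ as well, then $[V,W]$ has linear part $[W'(x), V'(x)]$.

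\begin{proposition}
\label{prop-brackets}
Assume that \eqref{cond} holds for all $(p,q) \in U^{[2]}$. Let $(p_1, \dots, p_m) \in U^{[m]}$ and $r \geq 1$. Then the subalgebra $\fb \subseteq \fg$ of fields of order at least $r$ at $p_2, \dots, p_m$ maps onto $E_{p_1}$. In particular, the evaluation map $\fg \to \bigoplus_i T_{p_i} X$ is surjective.
\end{proposition}

\begin{proof}
We may assume $m \geq 2$. Put $p = p_1$ and $T = T_p X$. Since $n \geq 2$, we have $[\fsl(T), \fsl(T)] = \fsl(T)$.

First fix a single point $q \neq p$. Let $\fa \subseteq \fg$ be the subalgebra of fields that vanish at $p$ and $q$ and have a scalar linear part at $q$. By \eqref{cond}, every endomorphism of $T$ is, up to adding a scalar, the linear part at $p$ of an element of $\fa$. So the elements of $\fa_1 = [\fa, \fa]$ have order at least $2$ at $q$, and their linear parts at $p$ fill $\fsl(T)$. Define $\fa_{j+1} = [\fa_1, \fa_j]$. By induction, the elements of $\fa_j$ vanish at $p$ and have order at least $j+1$ at $q$, while their linear parts at $p$ still fill $\fsl(T)$.

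Now let $A_2, \dots, A_m \in \fsl(T)$. By the preceding paragraph there are fields $V_j \in \fg$ that vanish at $p$, satisfy $V_j'(p) = A_j$, and have order at least $r+m$ at $p_j$. For $V \in \fg$ put
\[
V^* = [ \dots [[V, V_2], V_3], \dots, V_m].
\]
The field $V_j$ is involved in at most $m-1$ brackets, each of which costs at most one order of vanishing at $p_j$. Therefore $V^* \in \fb$.

We have $V^*(p) = A_m \cdots A_2 V(p)$. The value $V(p)$ is arbitrary by \eqref{cond}, and we may take each $A_j$ to be the invertible matrix $\operatorname{diag}(1, \dots, 1, 1-n)$. Hence $\fb$ takes every value at $p$. If instead $V$ vanishes at $p$ with linear part $A_1 \in \fsl(T)$, then $V^*$ vanishes at $p$ with linear part $[A_m, [\dots, [A_2, A_1] \dots ]]$. These operators span $\fsl(T)$. Thus $\fb$ maps onto $E_p$.

The last assertion follows by letting each $p_i$ play the role of $p_1$.
\end{proof}

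To return from Lie algebras to groups we need a well-known observation.

\begin{lemma}
\label{lem-open}
Let $G$ be a group of automorphisms of a smooth variety $Y$, generated by $\Ga$-subgroups. Suppose that the velocity fields of these subgroups and of their $G$-conjugates generate a Lie algebra spanning every tangent space. Then $G$ is transitive on $Y$.
\end{lemma}

\begin{proof}
The orbits of $G$ are locally closed by \cite[Proposition 1.3]{AFKKZ}, and they are smooth by homogeneity. The velocity fields are tangent to them, hence so are all their brackets. Every orbit is thus open, and $Y$ is irreducible.
\end{proof}

\section{Existence of infinitely transitive pairs}
\label{secmain}

We will need the following version of Kleiman's transversality theorem. A set of negative dimension is understood to be empty.

\begin{theorem}[{\cite[Theorem 1.15]{AFKKZ}}]
\label{thm-kleiman}
Let a variety $W$ be homogeneous under a group generated by a conjugation invariant family of $\Ga$-subgroups. Then there are members $K_1, \dots, K_s$ of the family with the following property. For any locally closed $Y, Z \subseteq W$, the inequality
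\[
\dim (gY \cap Z) \leq \dim Y + \dim Z - \dim W
\]
holds for $g = k_1 \cdots k_s$ whenever $(k_1, \dots, k_s)$ lies in a certain dense open subset of $K_1 \times \dots \times K_s$.
\end{theorem}

\begin{cor}
\label{cor-kleiman}
Let each of $W_1, \dots, W_r$ be a variety of the form $\Omega^{[m]}$ or $\cE_m$, and let $Y_i, Z_i \subseteq W_i$ be locally closed. Then there is a single $g \in S$ with
\[
\dim (gY_i \cap Z_i) \leq \dim Y_i + \dim Z_i - \dim W_i \quad \text{for all } i.
\]
\end{cor}

\begin{proof}
Each $W_i$ is homogeneous under $S$, by Theorem \ref{thm-afkkz} and Proposition \ref{prop-trans}. Let $\gamma_i \colon \Aff^{s_i} \to S$ be the family of products given by Theorem \ref{thm-kleiman} for $W_i$, and consider $g = \gamma_1(t_1) \cdots \gamma_r(t_r)$. The parameters $(t_1, \dots, t_r)$ violating the $i$-th inequality form a constructible set. Fix all $t_j$ with $j \neq i$, and apply Theorem \ref{thm-kleiman} to the corresponding translates of $Y_i$ and $Z_i$. It shows that the constructible set is not dense in any such slice, so it is not dense. A general parameter therefore satisfies all the inequalities.
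\end{proof}

\subsection{Orbits and zeros}

Let $\xi$ and $\eta$ be non-zero LNDs, and let $\varphi_t$ be the flow of $\xi$. The set
\[
L_\xi = \{ (p, \varphi_1(p), \dots, \varphi_n(p)) \,:\, p \in \Omega \setminus Z_\xi \} \subset \Omega^{[n+1]}
\]
is closed and has dimension $n$. Since $\dim Z_\eta \leq n-1$, we have
\begin{equation}
\label{count1}
\dim L_\xi + \dim Z_\eta^{[n+1]} \leq n + (n+1)(n-1) < \dim \Omega^{[n+1]} .
\end{equation}
If these two sets are disjoint, then $\eta$ has only finitely many zeros on each non-trivial orbit of $\xi$ in $\Omega$. Note that $gL_\xi = L_{g_*\xi}$ and $gZ_\eta = Z_{g_*\eta}$ for $g \in S$.

\subsection{Jets at integer times}

Put $M = 2n + 2d$ and consider the two sets of times
\[
I = \{1, 2, \dots, M\} \quad \text{and} \quad I' = \{M, 2M, \dots, M^2\}.
\]
For $\Theta \in \{I, I'\}$, let $B_\Theta \subset \Omega^2$ be the open set of pairs $(p,q)$ for which the $2M$ points $\varphi_t(p), \varphi_t(q)$ with $t \in \Theta$ are distinct. It is invariant under the diagonal action of $\varphi_t$. We claim that
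\begin{equation}
\label{cover}
(\Omega \setminus Z_\xi)^{[2]} \subseteq B_I \cup B_{I'} .
\end{equation}
Indeed, such a pair lies outside $B_\Theta$ only if $q = \varphi_\tau(p)$ for a non-zero difference $\tau$ of elements of $\Theta$. The time $\tau$ is unique, and $I$ and $I'$ have no non-zero difference in common.

Let $\Sigma_\Theta \subset \cE_{2M}$ be the closed set of tuples $(e_t, e'_t)_{t \in \Theta}$ with the following property. For some $(p,q) \in B_\Theta$, the classes $e_t$ and $e'_t$ are based at $\varphi_t(p)$ and $\varphi_t(q)$, and the $M$ vectors
\[
\bigl( (\varphi_{-t})_* e_t, \, (\varphi_{-t})_* e'_t \bigr), \qquad t \in \Theta,
\]
do \emph{not} span $E_p \oplus E_q$. The matrices of size $2d \times M$ and rank less than $2d$ have codimension $M - 2d + 1 = 2n+1$. Hence
\[
\dim \Sigma_\Theta \leq 2n + 2dM - (2n+1) = 2dM - 1 .
\]
On the other hand, the closed set
\[
Y_\eta = \bigl\{ ([\eta]_{x_1}, \dots, [\eta]_{x_{2M}}) \,:\, (x_1, \dots, x_{2M}) \in (\Omega \setminus Z_\eta)^{[2M]} \bigr\} \subset \cE_{2M}
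\]
has dimension $2nM$, and $gY_\eta = Y_{g_*\eta}$ for $g \in S$. We obtain
\begin{equation}
\label{count2}
\dim Y_\eta + \dim \Sigma_\Theta < \dim \cE_{2M} .
\end{equation}

\begin{proposition}
\label{prop-pair}
Let $\xi$ and $\eta$ be non-zero LNDs. There is a conjugate $\zeta = g_*\eta$ with $g \in S$ such that
\[
\codim (Z_\xi \cap Z_\zeta) \geq \codim Z_\xi + \codim Z_\eta
\]
and the following holds. Let $G$ be the group generated by the flows of $\xi$ and $\zeta$, and let $\fg$ be the Lie algebra generated by the $G$-conjugates of $\xi$ and $\zeta$. Then \eqref{cond} holds for every pair of distinct points of $U = \Omega \setminus (Z_\xi \cap Z_\zeta)$.
\end{proposition}

\begin{proof}
Apply Corollary \ref{cor-kleiman} to the pair $Z_\eta, Z_\xi \subset \Omega$, to the pair in \eqref{count1}, to the same pair with $\xi$ and $\eta$ exchanged, and to the two pairs in \eqref{count2}. We get $\zeta = g_* \eta$ satisfying the codimension estimate and the following conditions:
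\begin{enumerate}[label=(\alph*)]
\item $\zeta$ has finitely many zeros on each non-trivial orbit of $\xi$ in $\Omega$;
\item $\xi$ has finitely many zeros on each non-trivial orbit of $\zeta$ in $\Omega$;
\item $Y_\zeta$ meets neither $\Sigma_I$ nor $\Sigma_{I'}$.
\end{enumerate}

Let $(p,q) \in U^{[2]}$. As $\fg$ is $G$-invariant, we may replace this pair by any of its $G$-translates.

First apply the flow of $\zeta$ for a general time. A point of $U$ at which $\zeta$ vanishes stays in place and is not a zero of $\xi$. Any other point is moved off $Z_\xi$ by (b). So we may assume $p, q \notin Z_\xi$. By \eqref{cover}, the pair then lies in $B_\Theta$ for $\Theta = I$ or $\Theta = I'$.

Next apply the flow of $\xi$ for a general time. The pair stays in $B_\Theta$, and by (a) we may assume that $\zeta$ vanishes at none of the points $\varphi_t(p), \varphi_t(q)$ with $t \in \Theta$.

The classes of $\zeta$ at these $2M$ points form an element of $Y_\zeta$, which by (c) does not lie in $\Sigma_\Theta$. This says that the images of the fields $(\varphi_{-t})_* \zeta \in \fg$, for $t \in \Theta$, span $E_p \oplus E_q$.
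\end{proof}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $H_j$ be the flow of the LND $\xi_j$, so that $\Omega^{H_j} = Z_{\xi_j}$. We argue by induction on $N$.

For $N = 2$, apply Proposition \ref{prop-pair} with $\xi = \xi_1$ and $\eta = \xi_2$. The set $U = \Omega \setminus \Omega^G$ is open and $G$-invariant, and $\Omega^G$ has the required codimension. By Proposition \ref{prop-brackets}, the algebra $\fg$ spans every tangent space of $U^{[m]}$. By Lemma \ref{lem-open}, the group $G$ is transitive on $U^{[m]}$ for all $m$.

For $N > 2$, let $G'$ be the group obtained from $H_1, \dots, H_{N-1}$. Corollary \ref{cor-kleiman} and \eqref{count1} give a conjugate $\zeta = (g_N)_* \xi_N$ such that $\xi_1$ has finitely many zeros on each non-trivial orbit of $\zeta$ in $\Omega$, and
\[
\codim (\Omega^{G'} \cap Z_\zeta) \geq \codim \Omega^{G'} + \codim Z_{\xi_N} .
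\]
Let $G$ be generated by $G'$ and the flow of $\zeta$. Then $\Omega^G = \Omega^{G'} \cap Z_\zeta$. Since $\Omega^{G'} \subseteq Z_{\xi_1}$, the flow of $\zeta$ at a general time moves any given finite subset of $\Omega \setminus \Omega^G$ into $\Omega \setminus \Omega^{G'}$. There $G'$ is infinitely transitive, which finishes the proof.
\end{proof}

\section{Interpolation of jets}
\label{secjets}

Suppose that $\Omega$ carries a nowhere vanishing regular $n$-form $\omega$. For the flow $\varphi_t$ of an LND, the ratio $\varphi_t^* \omega / \omega$ is an invertible function on $\Aff^1 \times \Omega$. It is thus independent of $t$ and equal to $1$. So $S$ preserves $\omega$. The next result was proved for the full group $S$ of a flexible variety in \cite[Theorem 4.14]{AFKKZ}. Here two $\Ga$-subgroups are enough.

\begin{theorem}
\label{thm-jets}
Let $G$ be the group constructed in Theorem \ref{mainthm}, and let $U = \Omega \setminus \Omega^G$. Let $(p_i), (q_i) \in U^{[m]}$, and let $\psi_i \colon (X, p_i) \to (X, q_i)$ be formal isomorphisms preserving $\omega$. Then for every $r \geq 1$ there is a $g \in G$ that has the same $r$-jet as $\psi_i$ at $p_i$ for all $i$.
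\end{theorem}

\begin{proof}
Moving both tuples by $G$ as in the last proof, we may assume $N = 2$. Let $\fg$ be as in Proposition \ref{prop-pair}. Its elements are divergence-free.

Let $P$ be the variety of $r$-jets of formal isomorphisms $(\Aff^n, 0) \to (U,x)$ that pull $\omega$ back to the standard form. It is a principal bundle over $U$. Its structure group is an extension of $\slgrp_n$ by a unipotent group, hence connected. The tangent space of $P$ at a point over $x$ is the space $D_x$ of $r$-jets at $x$ of divergence-free formal vector fields. We must show that $G$ is transitive on the variety of $m$-tuples in $P$ with distinct base points. By Lemma \ref{lem-open} it suffices to prove, for every $(p_i) \in U^{[m]}$, that the subalgebra $\fb \subset \fg$ of fields of order at least $r+1$ at $p_2, \dots, p_m$ maps onto $D_{p_1}$.

We follow the classical graded argument for transitive Lie algebras, cf.\ \cite{SS}. Let $\mathfrak{s}_j$ be the space of homogeneous polynomial vector fields of degree $j$ on $T = T_{p_1} X$ with zero divergence. It is an irreducible $\fsl(T)$-module. Let $\fb_j \subseteq \mathfrak{s}_j$ consist of the terms of degree $j$ of those elements of $\fb$ that have order at least $j$ at $p_1$. Then $[\fb_i, \fb_j] \subseteq \fb_{i+j-1}$. Proposition \ref{prop-brackets} gives $\fb_0 = T$ and $\fb_1 = \fsl(T)$.

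The same proposition shows that $\fg$ is infinite-dimensional, and hence so is $\fb$, which has finite codimension. A non-zero field has finite order at $p_1$, so $\fb_j \neq 0$ for infinitely many $j$. A non-zero homogeneous field of positive degree has a non-zero partial derivative, so bracketing with $\fb_0$ gives $\fb_j \neq 0$ for all $j$. By irreducibility, $\fb_j = \mathfrak{s}_j$.

The leading term of any divergence-free formal field lies in some $\mathfrak{s}_j$. Subtracting elements of $\fb$ one degree at a time, we conclude that $\fb$ maps onto $D_{p_1}$.
\end{proof}

\section{Miscellanea}

The main theorem has a consequence for groups generated by two \emph{elements}.

\begin{cor}
There are two automorphisms of $X$ and a dense open set $U \subseteq X$, invariant under both, such that for every $m$ all orbits of the group they generate in $U^{[m]}$ are Zariski dense.
\end{cor}

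\begin{proof}
Take the time-one maps of the two flows in Theorem \ref{mainthm} with $N = 2$. Since $\ZZ$ is Zariski dense in $\Ga$, the closure of any orbit in $U^{[m]}$ is invariant under both flows. It is therefore all of $U^{[m]}$.
\end{proof}

An open orbit alone does not imply infinite transitivity, as the following example of a type considered in \cite{AKZ} shows.

\begin{example}
The flows $(x + ty^2, y)$ and $(x, y + tx^2)$ generate a group which is transitive on $\Aff^2 \setminus \{0\}$. It commutes with $(x,y) \mapsto (\epsilon x, \epsilon^2 y)$ for a primitive cube root of unity $\epsilon$, so it is not even $2$-transitive. Thus the conjugation in Theorem \ref{mainthm} cannot be omitted.
\end{example}

\begin{remark}
Our conjugating automorphisms come from a general position argument and are not explicit. In particular, on a toric variety the generators need not be root subgroups. We also do not know whether the bound $n+1$ in Corollary \ref{maincor}(2) is optimal when every $\Ga$-subgroup fixes a divisor in $\Omega$.
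\end{remark}

\end{document}
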